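# Vitushkin's problem for the p-Laplacian, and the flatness of reflectionless measures in codimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact planar set of finite length is removable for Lipschitz $p$-harmonic functions, $1<p<\infty$, if and only if it is purely unrectifiable. The same holds for the minimal surface equation. The proof classifies the blow-ups of a solution. For the Laplacian we classify these blow-ups in every dimension, which answers the codimension-one case of a question of Jaye–Nazarov and Tolsa on reflectionless measures.

## 1. Introduction

Call $F:\mathbb R^n\to\mathbb R$, $n\ge2$, *admissible* if either

1. $F(\xi)=|\xi|^p/p$ with $1<p<\infty$, or
2. $F\in C^\infty$ and $D^2F>0$ everywhere, for example $F(\xi)=\sqrt{1+|\xi|^2}$.

Put $A=\nabla F$ and consider weak solutions of
$$\operatorname{div}A(\nabla u)=0.\tag{1}$$
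A compact set $E$ is *removable* if, for every open $\Omega\supset E$, every Lipschitz function on $\Omega$ that solves (1) in $\Omega\setminus E$ solves it in $\Omega$. It is *purely unrectifiable* if it meets every $C^1$ hypersurface in an $\mathcal H^{n-1}$-null set.

### Removable sets

On both sides of the Lipschitz class, removability is governed by Hausdorff measure. Let $0<\alpha<1$. Kilpeläinen and Zhong [KZ] proved that $E$ is removable for $C^{0,\alpha}$ $p$-harmonic functions exactly when $\mathcal H^{n-p+\alpha(p-1)}(E)=0$. Pokrovskii [P] proved that it is removable for $C^{1,\alpha}$ minimal graphs exactly when $\mathcal H^{n-1+\alpha}(E)=0$.

In the Lipschitz class, $\mathcal H^{n-1}(E)=0$ is sufficient. For the Laplacian, a set with $\mathcal H^{n-1}(E)<\infty$ is removable exactly when it is purely unrectifiable. Necessity comes from Calderón's theorem [C]; see [MP]. Sufficiency is due to David and Mattila [DM] for $n=2$ and to Nazarov, Tolsa and Volberg [NTV] for $n\ge3$. The holomorphic version is Vitushkin's conjecture, proved by David [D].

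Those proofs use singular integrals on $E$ and depend on linearity. For $p\ne2$, to my knowledge, neither implication was known, nor was any removable set of positive $\mathcal H^{n-1}$ measure.

**Theorem A.** *Let $F$ be admissible on $\mathbb R^2$, and let $E\subset\mathbb R^2$ be compact with $\mathcal H^1(E)<\infty$. Then $E$ is removable if and only if it is purely unrectifiable.*

In particular, the four-corner Cantor set is removable for every $p$. One implication holds in all dimensions.

**Theorem B.** *Let $F$ be admissible on $\mathbb R^n$, and let $E$ be compact and not purely unrectifiable. Then there is a Lipschitz $u:\mathbb R^n\to\mathbb R$ such that $\operatorname{div}A(\nabla u)$ is a nonzero signed measure supported on $E$.*

### Reflectionless measures

Let $\mathcal K(x)=x/|x|^n$, and let $\mu\ge0$ satisfy
$$\mu(B(x,r))\le Cr^{n-1}\quad\text{for all }x,r.\tag{2}$$
Take compactly supported Lipschitz cutoffs $0\le\chi_k\le1$ with $\chi_k=1$ on $B_k=B(0,k)$. Following Jaye and Nazarov, call $\mu$ *reflectionless* if
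$$\lim_{k\to\infty}\iint \mathcal K(x-y)\,(f(x)-f(y))\,\chi_k(x)\chi_k(y)\,d\mu(x)\,d\mu(y)=0\tag{3}$$
for every compactly supported Lipschitz $f$ with $\int f\,d\mu=0$.

Jaye and Nazarov [JN, Question 1.2(b)] asked whether Ahlfors regular reflectionless measures of integer dimension are flat. Tolsa [T, Question 4.10] asks this under the growth condition alone. The answer was known for one-dimensional measures, but was open in codimension one for $n\ge3$, even under Ahlfors regularity. Chen, Liu and Liu [CLL] recently proved flatness for certain finite-energy Lipschitz graph measures and for compact perturbations of flat measures.

**Theorem C.** *Every nonzero measure on $\mathbb R^n$ satisfying (2) and (3) is a constant multiple of $\mathcal H^{n-1}$ on a hyperplane.*

We do not prove the converse of Theorem B for nonlinear equations when $n\ge3$, and we do not treat reflectionless measures of higher codimension.

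### Method

We start from the removability argument of Chousionis, Magnani and Tyson [CMT], which builds on [CM]. They represent the defect of a Lipschitz solution as a bounded density times Hausdorff measure. They then blow up at a point of approximate continuity, where the density becomes constant.

These two steps do not need linearity, and we apply them *to all conservation laws of (1) at once*. The holomorphic case shows the mechanism. If $f$ is bounded and holomorphic off $E$, then so are $f^2$ and $f^3$. After blowing up, $f^2-c_2f$ and $f^3-c_3f$ are entire for suitable constants $c_2,c_3$, hence constant. A nonconstant blow-up therefore takes two values, and $c_2,c_3$ determine them. Sections 3 and 4 give nonlinear substitutes for these facts.

Several ideas are borrowed. The passage from conservation laws to rectifiability follows De Lellis and Otto [DO]. High-frequency conservation laws go back to Lax and DiPerna. Section 5 uses the Dahlberg–Kenig–Stein change of variables. Section 6 uses the stress-tensor form of stationarity (cf. [SS]), De Giorgi's harmonic approximation, and a standard point-picking argument.

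## 2. Two lemmas

Divergences of matrices are taken row by row, and $\langle g\rangle_B$ denotes the mean of $g$ over $B$. The *stress tensor* is
$$T(\xi)=\xi\otimes A(\xi)-F(\xi)I .$$
For smooth $u$ one has $\operatorname{div}T(\nabla u)=\nabla u\,\operatorname{div}A(\nabla u)$ wherever $F$ is smooth at $\nabla u$.

The first lemma is the Euclidean form of the representation theorem in [CMT].

**Lemma 1.** *Let $E$ be relatively closed in $\Omega\subset\mathbb R^n$, with $\mathcal H^{n-1}(E)<\infty$. Let $V\in L^\infty(\Omega;\mathbb R^n)$ be divergence free in $\Omega\setminus E$. Then $\operatorname{div}V=h\,\mathcal H^{n-1}|_E$ with $|h|\le C\|V\|_\infty$. If $V$ is continuous, then $h=0$.*

*Proof.* Let $\phi\in C_c^\infty(\Omega)$ and $K=E\cap\operatorname{supp}\phi$. Cover $K$ by finitely many balls with radii $r_j<\delta$ and $\sum r_j^{n-1}\le C\mathcal H^{n-1}(K)+\delta$. Let $\chi$ be the maximum of standard cutoffs for these balls. Then $\chi=1$ near $K$, $\int|\nabla\chi|\le C\sum r_j^{n-1}$, and $\int\chi\to0$ as $\delta\to0$. Since $\int V\cdot\nabla\phi=\int V\cdot\nabla(\chi\phi)$, we obtain
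$$\Big|\int V\cdot\nabla\phi\Big|\le C\|V\|_\infty\|\phi\|_\infty\,\mathcal H^{n-1}(E\cap\operatorname{supp}\phi).$$
The Riesz and Radon–Nikodym theorems give the first claim. For the second, apply the first to $V-V(x)$ on small balls about $x$. ∎

**Lemma 2.** *Let $A$ be continuous and strictly monotone. Suppose that the $u_j$ are uniformly Lipschitz, that $u_j\to u$ locally uniformly, and that the $\operatorname{div}A(\nabla u_j)$ are measures with locally uniformly bounded mass. Then $\Phi(\nabla u_j)\to\Phi(\nabla u)$ in $L^1_{\rm loc}$ for every continuous $\Phi$.*

*Proof.* Let $\phi\ge0$ be a cutoff. Testing with $\phi(u_j-u)$ gives $\int\phi A(\nabla u_j)\cdot\nabla(u_j-u)\to0$. Weak-* convergence gives $\int\phi A(\nabla u)\cdot\nabla(u_j-u)\to0$. Subtracting and using strict monotonicity, we see that $\nabla u_j\to\nabla u$ locally in measure. ∎

If the measures $\operatorname{div}A(\nabla u_j)$ are nonnegative, the mass bound follows by testing with a cutoff.

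## 3. A nonlinear Liouville theorem in the plane

**Proposition 3.** *Let $F$ be admissible, and let $U:\mathbb R^2\to\mathbb R$ be Lipschitz. Suppose that for some $c\in\mathbb R^2$,*
$$\mu:=\operatorname{div}A(\nabla U)\ge0,\qquad \operatorname{div}T(\nabla U)=c\,\mu .$$
*Then $U$ is the maximum of two affine functions, possibly equal.*

*Proof.* **Step 1: normalization.** We may assume that $A(\xi)=|\xi|^{p-2}\xi$ for large $|\xi|$. For smooth $F$ we arrange this with $p=2$, as follows. Let $L$ be the Lipschitz constant of $U$, and replace $F$ by $(\chi F+\Lambda\vartheta(|\xi|^2))/(2\Lambda)$. Here $\chi$ is a cutoff equal to $1$ on $B_{L+1}$. The smooth convex function $\vartheta$ vanishes on $[0,L^2]$, has $\vartheta'>0$ beyond, and has $\vartheta'=1$ eventually. For large $\Lambda$ the new integrand is admissible, and the hypotheses still hold.

Put $v=U-c\cdot x$, $z=-c$, and
$$G(\xi)=F(c+\xi)-F(c)-A(c)\cdot\xi,\qquad H=\xi\cdot\nabla G-G,\qquad S=\xi\otimes\nabla G-GI .$$
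The function $G$ is $C^1$ and strictly convex, with minimum $G(0)=0$. Away from $z$ it is smooth and $D^2G>0$. We have
$$S(\xi)=T(c+\xi)-c\otimes A(c+\xi)-\big[\xi\otimes A(c)-(A(c)\cdot\xi)I\big]+F(c)I.$$
The bracket is divergence free when $\xi$ is a gradient field. Hence $\operatorname{div}S(\nabla v)=0$. Note also that $S(\xi)\xi=H(\xi)\xi$ and $\det S=-GH$.

By strict convexity, $H$ increases strictly from $0$ to $\infty$ along each ray from the origin. For $a\ne0$, let $a^*$ be the point of the opposite ray with $H(a^*)=H(a)$, and put $0^*=0$. Then $a\mapsto a^*$ is a continuous involution.

Let $J$ be rotation by $\pi/2$. For $a\neq0$ the matrix $S(a^*)-S(a)$ annihilates $a^*-a$, so it equals $m(a)\otimes J(a^*-a)$ for a unique vector $m(a)$. Put $m(0)=0$. Since $S(\xi)=o(|\xi|)$ at $0$, the function $m$ is continuous. Define
$$\Psi_a(\xi)=S(\xi)-S(a)-m(a)\otimes J(\xi-a).$$
Then $\Psi_a=\Psi_{a^*}$ vanishes at $a$ and $a^*$, and $\operatorname{div}\Psi_a(\nabla v)=0$. So there are Lipschitz maps $w_a:\mathbb R^2\to\mathbb R^2$, depending continuously on $a$, with
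$$Dw_a=\Psi_a(\nabla v)J,\qquad w_a(0)=0 .$$

Let $T_0(e)=e\otimes e-I/p$ for $|e|=1$. These matrices are uniformly invertible. As $|a|\to\infty$ we have $S(a)=|a|^p(T_0(a/|a|)+o(1))$ and $|a^*|/|a|\to1$. Hence $m(a)=o(|a|^{p-1})$, and
$$|a|^{-p}w_a(x)=-T_0(a/|a|)Jx+o(1)|x|\quad\text{uniformly in }x.\tag{4}$$

**Step 2: $\Psi_a(\xi)$ is invertible for $\xi\notin\{a,a^*\}$.** For $a=0$ this follows from $\det S=-GH$. Let $a\ne0$ and $|e|=1$. The field $\Phi_e=\Psi_a^{\,T}e$ has the form
$$\Phi_e(\xi)=(e\cdot\xi)\nabla G(\xi)-G(\xi)e+\gamma J\xi+k$$
with constants $\gamma\in\mathbb R$ and $k\in\mathbb R^2$. Put $\beta(\eta,\xi)=G(\eta)-G(\xi)-\nabla G(\xi)\cdot(\eta-\xi)$, which is positive for $\eta\ne\xi$. Expanding both sides gives
$$(\Phi_e(\xi)-\Phi_e(\eta))\cdot(\xi-\eta)=(e\cdot\xi)\,\beta(\eta,\xi)+(e\cdot\eta)\,\beta(\xi,\eta).$$
So at two distinct zeros of $\Phi_e$, the numbers $e\cdot\xi$ and $e\cdot\eta$ have opposite signs or both vanish. Three distinct zeros would therefore all lie on the line $e^\perp$. But on that line $e\cdot\Phi_e$ is $-G$ plus an affine function, so it is strictly concave and has at most two zeros. Thus $\Phi_e$ vanishes only at $a$ and $a^*$.

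**Step 3: bounded distortion.** Let $a\notin\{z,z^*\}$. We claim that $|\Psi_a|^2\le C_a|\det\Psi_a|$ on any given bounded set. By Step 2 it suffices to check this near $a$ and $a^*$.

If $a=0$, then $|S|\lesssim|\xi|^2$ and $G\approx H\approx|\xi|^2$ near $0$, which suffices.

If $a\ne0$, then $D\Phi_e(a)=(e\cdot a)D^2G(a)+\gamma'J$ for some scalar $\gamma'$. Its determinant is $(e\cdot a)^2\det D^2G(a)+\gamma'^2$. If this vanished, we would have $a,a^*\in e^\perp$ and $D\Phi_e(a)=0$. The strictly concave function $e\cdot\Phi_e$ on $e^\perp$ would then have a double zero at $a$ and another zero at $a^*$, which is impossible. By compactness, $|\Psi_a(\xi)^Te|\approx|\xi-a|$ near $a$, uniformly in $e$. The same argument applies at $a^*$, and the claim follows.

The sign of $\det\Psi_a$ is constant on the connected set $\mathbb R^2\setminus\{a,a^*\}$. So $w_a$ is quasiregular, up to a reflection. By Stoïlow factorization [AIM, Chapter 5], such a map is either constant or a nonconstant holomorphic function composed with a homeomorphism. In the second case its zeros are isolated. Their number in a disc, counted with multiplicity, is the absolute value of the degree, provided none lies on the boundary.

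**Step 4: some $w_a$ vanishes identically.** By Lemma 2, there are $R_j\to\infty$ such that $v(R_jx)/R_j\to\tilde v$ with strong convergence of gradients. Then, for every $a$, we have $w_a(R_jx)/R_j\to\tilde w_a$ locally uniformly, where $D\tilde w_a=\Psi_a(\nabla\tilde v)J$. Step 3 and (4) apply to $\tilde w_a$ too.

By Step 2, $\tilde w_a\equiv0$ exactly when $\nabla\tilde v\in\{a,a^*\}$ a.e. So the set
$$Y=\{z,z^*\}\cup\{a:\tilde w_a\equiv0\}$$
is finite.

For $a\notin Y$, let $N(a)$ be the number of zeros of $w_a$ in the whole plane, with multiplicity. Choose $r$ with $\tilde w_a\ne0$ on $\partial B_r$. For all large $j$, the map $w_a$ has exactly $|\deg(\tilde w_a,B_r,0)|$ zeros in $B_{rR_j}$. Therefore
$$N(a)=|\deg(\tilde w_a,B_r,0)|.$$
The same $r$ works for nearby $a$, so $N$ is constant on the connected set $\mathbb R^2\setminus Y$. By (4) this constant is $1$. Thus for $a\notin Y$ the map $w_a$ vanishes only at the origin.

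Suppose that no $w_a$ vanishes identically. Then $w_z=w_{z^*}$ is nonzero on some open set, and the other $w_a$ with $a\in Y$ have isolated zeros. So there is $x\ne0$ with $w_a(x)\ne0$ for all $a\in Y$, and hence for all $a\in\mathbb R^2$.

In complex notation, however,
$$T_0(e^{i\theta})y=\tfrac12e^{2i\theta}\bar y+(\tfrac12-\tfrac1p)y,\qquad |\tfrac12-\tfrac1p|<\tfrac12.$$
By (4), the continuous map $a\mapsto w_a(x)$ has winding number $2$ on large circles. It must therefore have a zero, a contradiction.

**Step 5: conclusion.** By Steps 2 and 4, $\nabla v\in\{a,a^*\}$ a.e. for some $a$. If $a=0$, then $U$ is affine. Otherwise $v=g(e\cdot x)$ with $e=a/|a|$, and $g'$ takes at most two values. Since $\mu\ge0$, the function $t\mapsto e\cdot\nabla G(g'(t)e)$ is nondecreasing. By strict convexity, so is $g'$. ∎

## 4. Purely unrectifiable planar sets are removable

Fix $L$. Call a continuous field $\Phi$ on $\overline B_L$ a *conservation law* if $\operatorname{div}\Phi(\nabla u)=0$ for every local solution of (1) with $|\nabla u|\le L$. We allow complex values.

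For smooth $F$, Lipschitz solutions are smooth. A nonconstant $p$-harmonic function in a planar domain has isolated critical points and is smooth elsewhere [Man]. Isolated points are negligible by Lemma 1. Consequently the rows of $T$ are conservation laws. So is any continuous $\Phi$ that is smooth where $F$ is smooth with $D^2F>0$, and satisfies there
$$\operatorname{sym}D\Phi=\kappa\,D^2F\quad\text{for a scalar function }\kappa.\tag{5}$$
For $F=|\xi|^p/p$ it suffices to have this away from the origin.

For $a\ne b$ put
$$R_\Phi(a,b)=\frac{(\Phi(a)-\Phi(b))\cdot(a-b)}{(A(a)-A(b))\cdot(a-b)}.$$

**Lemma 4.** *There is a countable family $\mathcal F$ of conservation laws such that the numbers $R_\Phi(a,b)$, $\Phi\in\mathcal F$, determine the unordered pair $\{a,b\}\subset\overline B_L$.*

*Proof.* **The case $F=|\xi|^p/p$.** Use polar coordinates $(\rho,\theta)$ for $\xi$. For $\Phi=Pe_\rho+Qe_\theta$, condition (5) reads
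$$\rho P_\rho=(p-1)(P+Q_\theta),\qquad \rho Q_\rho-Q+P_\theta=0 .$$
For $k\ge1$, let $\lambda_k$ be the larger root of $(\lambda-1)(\lambda-p+1)=(p-1)k^2$. Then
$$\Phi_k=\rho^{\lambda_k}e^{ik\theta}\big((\lambda_k-1)e_\rho-ik\,e_\theta\big)$$
solves the system and is continuous at $0$. Moreover $\lambda_k/k\to\sqrt{p-1}$.

Suppose that two different pairs give the same values of every $R_{\Phi_k}$. Subtracting and collecting terms, we get a nonempty finite set of distinct points $\xi_j$, and nonzero real vectors $y_j$, such that
$$\sum y_j=0,\qquad \sum\Phi_k(\xi_j)\cdot y_j=0\quad\text{for all }k.$$
There are at least two points, so $\rho=\max|\xi_j|>0$. Dividing by $k\rho^{\lambda_k}$ gives
$$\sum_{|\xi_j|=\rho}e^{ik\theta_j}\big(\sqrt{p-1}\,e_\rho(\theta_j)-ie_\theta(\theta_j)\big)\cdot y_j\longrightarrow0\qquad(k\to\infty).$$
Fix an index $l$ in this sum, multiply by $e^{-ik\theta_l}$, and average over $k$. This yields $y_l=0$, a contradiction.

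**The case of smooth $F$.** Let $\mathcal L\kappa=\operatorname{div}((\operatorname{cof}D^2F)\nabla\kappa)$. The cofactor matrix is divergence free, so $\mathcal L\kappa=0$ is the Saint-Venant compatibility condition for (5). Every solution $\kappa$ in $B_{L+1}$ thus yields a conservation law.

For this law, $R_\Phi(a,b)=\int\kappa\,d\omega_{a,b}$. Here $\omega_{a,b}$ is the probability measure on the segment $[a,b]$ with density proportional to $D^2F(\xi)(a-b)\cdot(a-b)$.

Let $\mathcal G$ be the Green function of $\mathcal L$ in $B_{L+2}$. Take $\kappa=\mathcal G(\cdot,\eta)$, with $\eta$ in a countable dense subset of the annulus $L+1<|\eta|<L+2$. If two pairs give the same values, the Green potential of $\omega_{a,b}-\omega_{a',b'}$ vanishes on the annulus. The complement of two segments in $B_{L+2}$ is connected, so by unique continuation the potential vanishes a.e. Hence the two measures coincide, and so do their supports. ∎

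**Proof of the "if" part of Theorem A.** Let $u$ be $L$-Lipschitz in $\Omega$ and solve (1) off $E$. Add the rows of $T$ to $\mathcal F$, and put $\nu=\mathcal H^1|_E$. By Lemma 1,
$$\operatorname{div}A(\nabla u)=h\nu,\qquad\operatorname{div}\Phi(\nabla u)=h_\Phi\nu\quad(\Phi\in\mathcal F),$$
with bounded densities. Suppose that $h\nu\ne0$. Replacing $u,F$ by $-u,F(-\,\cdot)$ if necessary, we may assume that $\nu\{h>0\}>0$.

At $\nu$-almost every $x$ we have $0<\limsup_{r\to0}\nu(B(x,r))/r<\infty$, and $E$ has no approximate tangent line at $x$ [Mat, Theorem 6.2 and Corollary 15.20]. Fix such an $x$ with $h(x)>0$ that is also a $\nu$-Lebesgue point of $h$ and of every $h_\Phi$. Set
$$u_r(y)=\frac{u(x+ry)-u(x)}r,\qquad \nu_r(B)=\frac{\nu(x+rB)}r .$$
Every sequence $r_j\to0$ has a subsequence along which $u_{r_j}\to U$ and $\nu_{r_j}\rightharpoonup\lambda$. By Lemma 2,
$$\operatorname{div}A(\nabla U)=h(x)\lambda,\qquad \operatorname{div}\Phi(\nabla U)=h_\Phi(x)\lambda .$$

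Proposition 3 applies to $U$. So either $\lambda=0$, or $U$ is the maximum of two affine functions with gradients $a\ne b$. In the second case $R_\Phi(a,b)=h_\Phi(x)/h(x)$ for all $\Phi\in\mathcal F$. By Lemma 4, the pair $\{a,b\}$ does not depend on the sequence.

Thus every nonzero limit of $\nu_r$ equals $\vartheta\mathcal H^1|_\ell$, where the constant $\vartheta>0$ and the direction of the line $\ell$ are fixed. A nonzero limit exists because the upper density is positive.

It remains to exclude the zero limit and lines that miss the origin. Let $g(r)=\int(1-|y|)_+\,d\nu_r$. Let $\gamma(t)$ be the same integral against $\vartheta\mathcal H^1|_\ell$ when $\operatorname{dist}(0,\ell)=t$. The function $\gamma$ is strictly decreasing on $[0,1]$ and zero afterwards. If $\nu_{r_j}\rightharpoonup\vartheta\mathcal H^1|_\ell$ and $s_j\to s>0$, then
$$g(s_jr_j)\to\gamma(\operatorname{dist}(0,\ell)/s).\tag{6}$$

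Fix $t\in(0,1)$. Taking $s$ large in (6), we find arbitrarily small $r$ with $g(r)\ge\gamma(t)$. There is also $r_0>0$ such that
$$r<r_0,\quad g(r)\ge\gamma(t)\quad\Longrightarrow\quad g(sr)\ge\gamma(t)\ \text{ for all }s\in[2,4].$$
Indeed, otherwise (6) would give $t'\le t$ and $s\ge2$ with $\gamma(t'/s)\le\gamma(t)$, which is false.

Iterating this implication gives $g\ge\gamma(t)$ on all of $(0,r_0)$. Since $t$ is arbitrary, every limit of $\nu_r$ is nonzero and its line passes through $0$. Hence $\nu_r$ converges as $r\to0$ to $\vartheta\mathcal H^1$ on a single line through $0$. This line is an approximate tangent to $E$ at $x$, a contradiction. ∎

## 5. Proof of Theorem B

This also proves the "only if" part of Theorem A. In this section $C$ depends only on $n$, and $\varepsilon=\varepsilon(n)>0$ is small.

**Reductions.** Let $\Lambda=D^2F(e_1)^{-1/2}$, and look for $u(x)=x_1+\delta v(\Lambda x)$ with $|\nabla v|\le1$. The flux in the resulting equation for $v$ is
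$$\delta^{-1}\Lambda\big(A(e_1+\delta\Lambda\xi)-A(e_1)\big).$$
It tends to $\xi$ in $C^1(B_2)$ as $\delta\to0$. For small $\delta$ it therefore agrees on $\overline B_1$ with $\xi+N(\xi)$, where $N\in C_c^\infty$, $N(0)=0$ and $|DN|\le\varepsilon$.

After replacing $E$ by $\Lambda E$, it suffices to find $v$ with $|\nabla v|\le1$ such that $\operatorname{div}(\nabla v+N(\nabla v))$ is a nonzero measure on $E$. This class of problems is invariant under rigid motions and dilations.

Zoom in at a density point of $E$ in a $C^1$ hypersurface, and cut off the graphing function. We may then assume that $E$ contains the graph of $\varphi$ over $K_1\cup K_2$, where:

- $\varphi\in C_c^1(\mathbb R^{n-1})$ is supported in $B_2$ and $|\nabla\varphi|\le\varepsilon$;
- $K_1,K_2$ are disjoint compact sets with $|K_i|\ge1/C$.

Write points as $(x,t)\in\mathbb R^{n-1}\times\mathbb R$. With a standard mollifier $\eta$, set
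$$\Theta(x,t)=\int\varphi(x+ty)\eta(y)\,dy,\qquad \rho(x,t)=(x,t+\Theta(x,t)),\qquad M=D\rho .$$
Then $|\nabla\Theta|\le2\varepsilon$, so $\rho$ is a bi-Lipschitz homeomorphism. It maps $\{t=0\}$ onto the graph of $\varphi$. For $0<\kappa<1$, define probability densities $g_1,g_2$ by
$$(\det M)\,g_i\circ\rho=\tilde g_i:=\frac{\mathbf 1_{K_i\times[0,\kappa]}}{\kappa|K_i|}.$$

**Step 1: a source that switches off when the gradient reaches 1.** Let $B$ be a closed ball containing the supports of $g_1$ and $g_2$. For $\psi\in C(B;[0,1])$ put
$$f=\varepsilon\psi\Big(g_1\int g_2\psi-g_2\int g_1\psi\Big).$$
This function is bounded, has compact support and has mean zero. Hence $\nabla\Delta^{-1}f\in W^{1,2}\cap W^{1,2n}$.

The operator $\mathcal R=\nabla\Delta^{-1}\operatorname{div}$ is bounded on $L^2\cap L^{2n}$. By the contraction principle, the equation
$$V=\nabla\Delta^{-1}f-\mathcal RN(V)$$
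has a unique solution in that space, and the solution depends continuously on $\psi$. Comparing $V$ with its translates bounds it in $W^{1,2}\cap W^{1,2n}$, uniformly in $\psi$.

By Morrey's embedding, the map $\psi\mapsto(1-|V|)_+|_B$ is therefore compact and continuous. Schauder's theorem gives a fixed point. For this fixed point, $V$ is a gradient $\nabla v$, and
$$\operatorname{div}(V+N(V))=f,\qquad f=0\ \text{ on }\{|V|\ge1\}.$$

Let $|e|=1$ and $\zeta=(e\cdot V-1)_+\in W^{1,2}$. Differentiate the equation in the direction $e$ and test with $\zeta$. This gives
$$(1-\varepsilon)\int|\nabla\zeta|^2\le\int f\,\partial_e\zeta=0.$$
So $\zeta=0$ for every $e$, which means $|V|\le1$.

**Step 2: the source stays on.** We show that, uniformly in $\kappa$,
$$\int g_i|V|\le C\varepsilon.\tag{7}$$
Put $\tilde V=V\circ\rho$, $W=\nabla(v\circ\rho)=M^T\tilde V$, $\tilde f=(\det M)f\circ\rho$, and
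$$G=(\det M)M^{-1}\big(\tilde V+N(\tilde V)\big)-M^T\tilde V .$$
Then $W,G\in L^2$ and $\operatorname{div}(W+G)=\tilde f$. Hence
$$W=P-\mathcal RG,\qquad\text{where }P=\nabla\Delta^{-1}\tilde f.$$

Let $\delta_yg(x,t)=g(x+y,t)-g(x,t)$. Since $|\tilde V|\le1$, we have pointwise
$$|G|\le C\varepsilon,\qquad|\delta_yG|\le C\varepsilon|\delta_yW|+C|\delta_y\nabla\Theta| .$$
Also $\|\delta_yW\|_2\le\|\delta_yP\|_2+\|\delta_yG\|_2$. Absorbing the last term gives
$$\|\delta_yG\|_2\le C\|\delta_yP\|_2+C\|\delta_y\nabla\Theta\|_2.$$
Therefore $[G]\le C[P]+C[\nabla\Theta]$ for the seminorm
$$[g]^2=\int_{\mathbb R^{n-1}}\|\delta_yg\|_2^2\,\frac{dy}{|y|^n}=c_n\iint|\xi|\,|\hat g(\xi,\tau)|^2\,d\xi\,d\tau .$$

Let $\mathcal F_x$ denote the Fourier transform in $x$. Then
$$|\mathcal F_x\nabla\Theta(\xi,t)|\le \frac{C|\xi||\hat\varphi(\xi)|}{1+|t\xi|},\qquad |\mathcal F_xP(\xi,t)|\le\int e^{-|\xi||t-s|}\,|\mathcal F_x\tilde f(\xi,s)|\,ds .$$
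We also have $|\tilde f|\le\varepsilon(\tilde g_1+\tilde g_2)$. Plancherel's theorem and Minkowski's inequality now give
$$[\nabla\Theta]\le C\|\nabla\varphi\|_2\le C\varepsilon,\qquad [P]+\sup_t\|P(\cdot,t)\|_2\le C\int\|\tilde f(\cdot,s)\|_2\,ds\le C\varepsilon .$$
Thus $[G]\le C\varepsilon$.

Let $Z=\mathcal RG-G_ne_n$. The symbol of $\mathcal R$ shows that $|\hat Z|\le C|\xi|(|\xi|^2+\tau^2)^{-1/2}|\hat G|$. By Cauchy–Schwarz in $\tau$, we get $\sup_t\|Z(\cdot,t)\|_2\le C[G]\le C\varepsilon$. Since $W=P-Z-G_ne_n$,
$$\int\tilde g_i|W|\le|K_i|^{-1/2}\sup_t\|(P-Z)(\cdot,t)\|_2+\|G\|_\infty\le C\varepsilon .$$
This proves (7).

**Step 3: the limit.** By (7), $\int g_i\psi=1-\int g_i|V|\ge\frac12$. So $f$ has integral at least $\varepsilon/4$ over the support of $g_1$, while $\|f\|_1\le2\varepsilon$.

Let $\kappa\to0$ along a subsequence. The supports of $g_1$ and $g_2$ shrink to disjoint compact subsets of $E$. So $f$ converges weakly to a nonzero measure on $E$. The $1$-Lipschitz functions $v-v(0)$ converge locally uniformly, and by Lemma 2 the equation passes to the limit. ∎

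## 6. Proof of Theorem C

From now on $T(\xi)=\xi\otimes\xi-\frac12|\xi|^2I$. For a gradient field $V\in L^2_{\rm loc}$ and a constant vector $c$,
$$\operatorname{div}T(V-c)=\operatorname{div}T(V)-c\operatorname{div}V.\tag{8}$$
We study functions $v$ on $\mathbb R^n$ such that
$$\mu=\Delta v\ge0,\qquad\operatorname{div}T(\nabla v)=0.\tag{9}$$
Let $\|\cdot\|_*$ be the BMO seminorm defined with $L^2$ means.

### 6.1. Reduction to a Liouville theorem

**Lemma 5.** *There is $\varepsilon_*\in(0,1)$ with the following property. If $v$ satisfies (9), $\|\nabla v\|_*\le1$, $|e|=1$ and $\langle|\nabla v-e|^2\rangle_{B(x,2r)}\le\varepsilon_*$, then $\mu(B(x,r))=0$.*

*Proof.* Let $m$ and $\mathcal E$ be the mean and variance of $\nabla v$ on a ball $B(y,\rho)$, and suppose $|m|\ge\frac12$. By (8), $m\mu=-\operatorname{div}T(\nabla v-m)$. Hence
$$\mu(B(y,\rho/2))\le C\rho^{n-1}\mathcal E.\tag{10}$$
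The John–Nirenberg inequality, interpolation and Morrey's inequality show that $v-m\cdot x$ has oscillation at most $C\rho\mathcal E^\gamma$ on the ball, for some $\gamma(n)>0$. So the harmonic replacement $h$ of $v$ in $B(y,\rho/2)$ satisfies
$$\int|\nabla(v-h)|^2=\int(h-v)\,d\mu\le C\rho^n\mathcal E^{1+\gamma}.$$

The variance on $B(y,\theta\rho)$ is therefore at most $C(\theta^2+\theta^{-n}\mathcal E^\gamma)\mathcal E$. For a fixed small $\theta$ and small $\mathcal E$, this is at most $\theta^{3/2}\mathcal E$. The mean changes by at most $\theta^{-n/2}\sqrt{\mathcal E}$.

If $\varepsilon_*$ is small, we can thus iterate indefinitely, starting from $B(y,r)$ for any $y\in B(x,r)$. Then (10) gives $\mu(B(y,\rho))=O(\rho^{n+1/2})$ uniformly in $y$. Hence $\mu(B(x,r))=0$. ∎

Let $\mu\ne0$ satisfy (2) and (3), and put $V_k=|S^{n-1}|^{-1}\mathcal K*(\chi_k\mu)$. By (2) and the usual splitting into near and far parts, the $V_k$ are bounded in BMO. After subtracting constants, they converge in $L^2_{\rm loc}$ to a gradient field $V\in\mathrm{BMO}$ with $\operatorname{div}V=\mu$.

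For $f\in C_c^\infty$, the double integral in (3) equals $2|S^{n-1}|\langle\operatorname{div}T(V_k),f\rangle$. For smooth densities this is the identity $\operatorname{div}T(V)=V\operatorname{div}V$, symmetrized. The general case follows by mollification, because by (2) the region $|x-y|<\delta$ contributes $O(\delta)$ uniformly.

By (3) and (8), $\operatorname{div}T(V)$ annihilates every $f$ with $\int f\,d\mu=0$. So it equals $c\mu$ for a constant vector $c$, and $\nabla v=V-c$ satisfies (9).

This $v$ is Lipschitz. To see this, multiply $v$ by a constant so that $\|\nabla v\|_*^2\le\varepsilon_*$. The mean $m$ of $\nabla v$ on any ball centered on $\operatorname{supp}\mu$ has $|m|<1$, since otherwise Lemma 5 would apply to $v/|m|$. This bounds $\nabla v$ a.e. on the support. At a point $y$ at distance $d>0$ from the support, $\nabla v(y)=\langle\nabla v\rangle_{B(y,d)}$. This is within $C$ of the mean over a ball of radius $2d$ centered on the support.

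Theorem C thus follows from the next statement.

**Proposition 6.** *A Lipschitz solution of (9) on $\mathbb R^n$ is affine or has the form $a|e\cdot x-t|+b$.*

### 6.2. Identities

Let $\mathcal S$ be the class of solutions of (9) with $|\nabla v|\le1$. It is invariant under rigid motions and under $v\mapsto v(r\,\cdot)/r$. By Lemma 2 it is compact modulo constants, with strong convergence of gradients.

For $v\in\mathcal S$ and a unit vector $e$, let $\nabla_e'v$ be the component of $\nabla v$ orthogonal to $e$. Put
$$s=1-|\nabla v|^2\ge0,\qquad q_e=s+2|\nabla'_ev|^2,$$
$$\alpha(x,r)=\min_e\langle|\nabla_e'v|^2\rangle_{B(x,r)},\qquad Q(x,r)=\min_e\langle q_e\rangle_{B(x,r)}=\langle s\rangle_{B(x,r)}+2\alpha(x,r).$$

When $e=e_n$ we drop the subscript. Indices $i,j$ run from $1$ to $n-1$ and are summed when repeated. Write $v_i=\partial_iv$, $\omega_i=v_nv_i$ and $b_{ij}=s\delta_{ij}+2v_iv_j$. Then $0\le b\le qI$, and the stress equation reads
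$$\partial_nq=2\partial_j\omega_j,\qquad 2\partial_n\omega_i=-\partial_jb_{ij}.$$
Consequently,
$$\partial_n^2q+\partial_i\partial_jb_{ij}=0,\tag{11}$$
$$\Delta s=-2\partial_n^2|\nabla'v|^2-2\partial_i\partial_j(v_iv_j),\tag{12}$$
$$\partial_n^2\omega_i+\partial_i\partial_j\omega_j=\partial_n\big(\partial_i|\nabla'v|^2-\partial_j(v_iv_j)\big).\tag{13}$$

Test (11) with a cutoff times $g(x_n)$, where $g''=\mathbf 1_{(t-\delta,t+\delta)}$ and $g(0)=g'(0)=0$. This gives
$$\int_{B_1\cap\{|x_n-t|<\delta\}}q\le C\delta\int_{B_2}q .\tag{14}$$

Next, test (12), in the optimal direction, with the compactly supported radial function whose Laplacian is the difference of the normalized indicators of two concentric balls. This gives
$$|\langle s\rangle_{B(x,r)}-\langle s\rangle_{B(x,r')}|\le C\alpha(x,r)\qquad(r/2\le r'\le r).\tag{15}$$

Finally, $|\nabla v|\sin\angle(e,e')\le|\nabla'_ev|+|\nabla'_{e'}v|$. Let $B'\subset B(x,r)$ be a ball of radius at least $r/4$ with $\langle s\rangle_{B'}\le\frac12$. Then optimal lines $\mathbb Re$ and $\mathbb Re'$ for the two balls satisfy
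$$\sin\angle(e,e')\le C\sqrt{\alpha(x,r)}.\tag{16}$$

### 6.3. Regularity where $Q$ is small

**Lemma 7.** *Let $v^k\in\mathcal S$ satisfy $\langle q^k\rangle_{B_2}\to0$ and $\langle|\nabla'v^k|^2\rangle_{B_2}\le a_k$, where $0<a_k\to0$. Along a subsequence, there are $t\in\mathbb R$ and a harmonic $\bar\omega:B_2\to\mathbb R^{n-1}$ with $\langle|\bar\omega|^2\rangle_{B_2}\le1$ such that the following holds. On each compact subset of $B_2\setminus\{x_n=t\}$, the $v^k$ are eventually harmonic, and uniformly*
$$\partial_nv^k\to\operatorname{sgn}(x_n-t),\qquad a_k^{-1/2}\nabla'v^k\to\operatorname{sgn}(x_n-t)\,\bar\omega .$$

*Proof.* A limit of the $v^k$ is subharmonic and has $q=0$ in $B_2$. So it equals $|x_n-t|$ plus a constant there, where $|t|\ge2$ is allowed. Lemma 5 gives harmonicity off the plane, and interior estimates give the convergence.

The field $\bar\omega$ is the weak $L^2$ limit of $a_k^{-1/2}\omega^k$. Dividing (13) by $\sqrt{a_k}$ and passing to the limit gives $\partial_n^2\bar\omega_i+\partial_i\partial_j\bar\omega_j=0$. Off the plane we have $\partial_i\bar\omega_j=\partial_j\bar\omega_i$. These identities involve only tangential derivatives, so they extend across the plane by using cutoffs in $x_n$. Hence $\Delta\bar\omega=0$. ∎

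If $0\in\operatorname{supp}\Delta v^k$ for all $k$, then $t=0$ in Lemma 7. By contradiction and scaling, there is therefore $c_0>0$ such that
$$x\in\operatorname{supp}\mu,\quad Q(x,r)\le c_0\quad\Longrightarrow\quad\mu(B(x,r))\ge c_0r^{n-1}.\tag{17}$$

**Lemma 8.** *There is $C_0$ with the following property. For each $\theta\in(0,\frac14)$ there is $\varepsilon(\theta)>0$ such that $Q(x,r)\le\varepsilon(\theta)$ implies $Q(x,\theta r)\le C_0Q(x,r)$.*

*Proof.* Consider any sequence with $0<a_k=Q^k(0,2)\to0$ and optimal direction $e_n$. By Lemma 7 and (14), along a subsequence $v^k_iv^k_j/a_k\to\bar\omega_i\bar\omega_j$ in $L^1(B_1)$. We may also assume that $s^k/a_k$ converges weakly to a measure $\bar s$ of mass at most $|B_2|$.

By (12), $\Delta\bar s$ is bounded in $B_1$ by a dimensional constant. Hence $\bar s+2|\bar\omega|^2\le C(n)$ in $B_{1/2}$, and so $\limsup Q^k(0,2\theta)/a_k\le C(n)$. The lemma follows by contradiction, with $C_0=C(n)+1$. ∎

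**Lemma 9.** *There are $\Lambda\ge2$ and $\varepsilon'>0$ with the following property. Suppose that $Q(0,\Lambda)\le\varepsilon'$, that $a\le\varepsilon'$, and that $\alpha(y,r)\le a$ whenever $|y|\le1$ and $\Lambda^{-1}\le r\le\Lambda$. Then $\alpha(0,1)\le a/2$.*

*Proof.* Fix a large $\Lambda$. Suppose there are counterexamples $v^k,a_k$ with $\varepsilon'\to0$. Rotate so that $e_n$ is optimal on $B_\Lambda$, and apply Lemma 7 on that ball. Then $|\bar\omega(0)|\le C$, and $|\bar\omega-\bar\omega(0)|\le C/\Lambda$ on $B_1$.

Let $e^k$ be the unit vector in the direction $(\sqrt{a_k}\,\bar\omega(0),1)$. On $B_1\cap\{|x_n-t|\ge1/\Lambda\}$ we have, uniformly,
$$a_k^{-1}|\nabla'_{e^k}v^k|^2\to|\bar\omega-\bar\omega(0)|^2\le C\Lambda^{-2}.$$

Cover the rest of $B_1$ by $C\Lambda^{n-1}$ balls $B(y,1/\Lambda)$ with $|y|\le1$. Join each of them to $B_\Lambda$ by doubling its radius $O(\log\Lambda)$ times. For large $k$, (16) applies at each step. So the optimal line of each small ball makes an angle at most $C\sqrt{a_k}\log\Lambda$ with $e^k$. The mean of $|\nabla'_{e^k}v^k|^2$ on that ball is then at most $Ca_k(\log\Lambda)^2$.

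Altogether,
$$\limsup_k\frac{\alpha^k(0,1)}{a_k}\le C\Lambda^{-2}+C\Lambda^{-1}(\log\Lambda)^2.$$
This is less than $\frac12$ for large $\Lambda$, a contradiction. ∎

**Lemma 10.** *There is $\varepsilon_1>0$ with the following property. If $v\in\mathcal S$ and $Q(0,4)\le\varepsilon_1$, then there is a harmonic vector field $V$ on $B_{1/4}$ with $\nabla v(x)\in\{V(x),-V(x)\}$ a.e.*

*Proof.* Call a pair $(x,r)$ *good* if $Q(x,r)\le\varepsilon_0$, and *bad* otherwise. The constant $\varepsilon_0\le\min(\varepsilon',c_0,\frac12)$ is fixed below. Lemma 9 and induction on $m\geq0$ give the following statement.

(∗) If every $(y,\rho)$ with $|y-x|\le(\Lambda^m-1)r$ and $\Lambda^{-m}r\le\rho\le\Lambda^mr$ is good, then $\alpha(x,r)\le2^{-m}\varepsilon_0$.

**Step 1: for small $\varepsilon_1$, all pairs with $|x|\le1$ and $r\le1$ are good.** We have $Q(y,\rho)\le(4/\rho)^n\varepsilon_1$ for $|y|\le3$ and $\rho\le1$. So all bad pairs in this range have $\rho\le\delta$, where $\delta\to0$ as $\varepsilon_1\to0$.

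Suppose that $(x,r_0)$ is bad, with $|x|\le1$ and $r_0\le1$. If there is a bad $(y,\rho)$ with $2r_0\le\rho\le1$ and $|y-x|\le\sqrt\rho$, replace $(x,r_0)$ by it, and repeat. The total displacement is at most $4\sqrt\delta<1$, and the process stops. We obtain a bad pair $(x,r_0)$, with $|x|\le2$ and $r_0\le\delta$, such that every $(y,\rho)$ with
$$\max(2r_0,|y-x|^2)\le\rho\le1$$
is good.

For $2r_0\le r\le1$, apply (∗) with the largest $m$ such that $\Lambda^m\le\min(r/(2r_0),r^{-1/3})$. With $\beta=\log2/(3\log\Lambda)$, this gives
$$\alpha(x,r)\le4\varepsilon_0\big((r_0/r)^\beta+r^\beta\big).$$
Summing (15) over dyadic scales, we get for $2r_0\le r\le\theta\le1$
$$Q(x,r)\le Q(x,\theta)+C_1\varepsilon_0\big((r_0/r)^\beta+\theta^\beta\big),$$
where $C_1$ depends only on $n$.

Fix $\theta<\frac14$ with $C_0C_1\theta^\beta\le\frac14$, and then fix $\varepsilon_0\le\varepsilon(\theta)$. For small $\varepsilon_1$ we have $r_0\le\theta^2$. The pair $(x,r_0/\theta)$ is good, so Lemma 8 gives
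$$Q(x,r_0)\le C_0Q(x,r_0/\theta)\le C_0(4/\theta)^n\varepsilon_1+\varepsilon_0/2.$$
For small $\varepsilon_1$ this is less than $\varepsilon_0$, which contradicts badness.

**Step 2: a continuous branch of the gradient.** By Step 1 and (∗), $\alpha(x,r)\le Cr^\beta$ for $|x|,r\le\frac12$. By (15), the means $\langle s\rangle_{B(x,r)}$ converge uniformly on $B_{1/2}$ as $r\to0$. So $s$ has a continuous representative there, and $s\le\frac12$.

By (16), the optimal lines converge to a continuous line field. This field contains $\nabla v$ at every Lebesgue point. Orient it by a continuous unit field $e(x)$, and put $V=\sqrt{1-s}\,e$. Then $V$ is continuous and nonzero, and $\nabla v=\pm V$ a.e.

**Step 3: the branch is harmonic.** Off $\operatorname{supp}\mu$, the function $v$ is harmonic and the sign is locally constant. So $V$ is divergence free and curl free there. By (17) and a covering argument, $\mathcal H^{n-1}(B_{1/4}\cap\operatorname{supp}\mu)<\infty$. Each component of the curl is the divergence of a continuous field. By Lemma 1, the divergence and curl of $V$ vanish in all of $B_{1/4}$. Hence $V$ is harmonic. ∎

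### 6.4. Unique continuation

**Lemma 11.** *If $v\in\mathcal S$ and $q_e=0$ a.e. on some ball, then $q_e=0$ a.e. on $\mathbb R^n$.*

*Proof.* Take $e=e_n$ and write $x=(x',x_n)$.

**Vertical propagation.** Suppose that $q=0$ on $B_{2r}$. Let $\ell=r^2-|x'|^2-\gamma x_n$ with $\gamma>0$. Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[r,\infty)$. Test (11) with $\psi=\chi(x_n)\ell_+^k$.

On the part of the support of $\psi$ where $x_n\le r$, we have $q=0$. Where $x_n>r$,
$$q\,\partial_n^2\psi+b_{ij}\partial_i\partial_j\psi\ge k\ell_+^{k-2}\big((k-1)\gamma^2-Cr^2\big)q .$$
Taking $k$ large shows that $q=0$ on $\{x_n>r,\ \ell>0\}$. Let $\gamma\to0$, and argue in the same way downwards. We conclude that $q=0$ on the cylinder $\{|x'|<r\}$.

**Lateral propagation.** After translating and rescaling, we may assume that $q=0$ on $\{|x'|<1\}$. There $v=g(x_n)$, with $g$ convex and $|g'|=1$. After a vertical translation, $g$ is affine on $[0,\infty)$. Put $w=v-g(x_n)$ on $\mathbb R^n$.

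For every ball $B$ of radius $r$ with $4B\subset\{x_n>0\}$,
$$\int_B|\nabla w|^2\le Cr^{-2}\int_{4B}w^2.\tag{18}$$
Indeed, if $r^{-2}\langle w^2\rangle_{4B}$ is below a small dimensional constant, then Lemmas 2 and 5 show that $w$ is harmonic in $\frac32B$. In that case (18) is Caccioppoli's inequality. Otherwise (18) follows from $|\nabla w|\le2$.

Fix $t>2$. For large $k$ put
$$\phi=|x'|+\sqrt{1+(x_n-t)^2},\qquad\psi=e^{-k\phi},\qquad \nu=x'/|x'|.$$
We may test (11) with $\psi$, since $q$ and $b$ are bounded and vanish for $|x'|<1$. As $D^2\phi$ is bounded for $|x'|\ge1$, we get
$$\int\psi\,\big(s+2(\partial_\nu w)^2\big)\le\frac Ck\int\psi q.\tag{19}$$

The function $w$ vanishes for $|x'|<1$. For $\varrho\ge1$ and large $k$, the weight $e^{-k\varrho}\varrho^{n-2}$ has logarithmic derivative at most $-k/2$. Integration by parts along horizontal rays therefore gives
$$k^2\int\psi w^2\le16\int\psi(\partial_\nu w)^2.\tag{20}$$

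Cover $\{x_n\ge1\}$ by balls $B$ of radius $1/k$ such that the balls $4B$ have bounded overlap. On each $4B$, the weight $\psi$ varies by a bounded factor. So (18) gives
$$\int\psi|\nabla'v|^2\le Ck^2\int\psi w^2+\int_{\{x_n<1\}}\psi.\tag{21}$$

Combining (19)–(21), we obtain
$$\int\psi q\le\frac Ck\int\psi q+Ce^{-k(t-1)}.$$
Absorb the first term and let $k\to\infty$. This shows that $q=0$ on $\{\phi<t-1\}$. As $t$ is arbitrary, every vertical line meets an open set on which $q=0$. Vertical propagation completes the proof. ∎

### 6.5. Proof of Proposition 6

Assume that $v$ is nonconstant, and normalize it so that $\|\nabla v\|_\infty=1$.

We claim that $Q(x,4R)\le\varepsilon_1$ for some $x$ and arbitrarily large $R$. Suppose not. Choose Lebesgue points $x_k$ of $\nabla v$ with $s(x_k)\to0$. As $r\to0$ we have $Q(x_k,r)\to s(x_k)$. By continuity in $r$, for large $k$ there is $r_k$ with $Q(x_k,4r_k)=\varepsilon_1$.

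Rescale $B(x_k,r_k)$ to $B_1$ and pass to a limit $\tilde v\in\mathcal S$. This limit has $Q(0,4)=\varepsilon_1$. The harmonic fields $V_k$ from Lemma 10 satisfy $|V_k|\le1$ and $|V_k(0)|\to1$. By the strong maximum principle, a subsequence converges to a constant unit vector $e$. So $\tilde v$ has $q_e=0$ on $B_{1/4}$. By Lemma 11 it has $q_e=0$ everywhere, which contradicts $Q(0,4)=\varepsilon_1$. This proves the claim.

For the radii $R$ in the claim, Lemma 10 and interior estimates show that $\nabla v\otimes\nabla v$ is $C/R$-Lipschitz on $B(x,R/8)$. Hence it is constant, and $\nabla v=\pm e$ a.e. for a fixed $e$. Thus $v$ is a convex function of $e\cdot x$ with slope $\pm1$. This proves Proposition 6, and with it Theorem C. ∎

## References

[AIM] K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton, 2009.

[C] A. P. Calderón, Cauchy integrals on Lipschitz curves and related operators, *Proc. Nat. Acad. Sci. USA* 74 (1977).

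[CLL] L. Chen, H. Liu, H. Liu, Rigidity of reflectionless Riesz measures and Sobolev estimates for Riesz transforms on Lipschitz graphs, arXiv:2609.32179.

[CM] V. Chousionis, P. Mattila, Singular integrals on self-similar sets and removability for Lipschitz harmonic functions in Heisenberg groups, arXiv:1012.2281.

[CMT] V. Chousionis, V. Magnani, J. T. Tyson, Removable sets for Lipschitz harmonic functions on Carnot groups, arXiv:1310.5827.

[D] G. David, Unrectifiable 1-sets have vanishing analytic capacity, *Rev. Mat. Iberoamericana* 14 (1998).

[DM] G. David, P. Mattila, Removable sets for Lipschitz harmonic functions in the plane, *Rev. Mat. Iberoamericana* 16 (2000).

[DO] C. De Lellis, F. Otto, Structure of entropy solutions to the eikonal equation, *J. Eur. Math. Soc.* 5 (2003).

[JN] B. Jaye, F. Nazarov, Reflectionless measures for Calderón–Zygmund operators II: Wolff potentials and rectifiability, *J. Eur. Math. Soc.* 21 (2019).

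[KZ] T. Kilpeläinen, X. Zhong, Removable sets for continuous solutions of quasilinear elliptic equations, *Proc. Amer. Math. Soc.* 130 (2002), 1681–1688.

[Man] J. Manfredi, $p$-harmonic functions in the plane, *Proc. Amer. Math. Soc.* 103 (1988).

[Mat] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge, 1995.

[MP] P. Mattila, P. V. Paramonov, On geometric properties of harmonic $\mathrm{Lip}_1$-capacity, *Pacific J. Math.* 171 (1995).

[NTV] F. Nazarov, X. Tolsa, A. Volberg, The Riesz transform, rectifiability, and removability for Lipschitz harmonic functions, arXiv:1212.5431.

[P] A. V. Pokrovskii, Removable singularities of solutions of the minimal surface equation, *Funktsional. Anal. i Prilozhen.* 39:4 (2005), 62–68.

[SS] E. Sandier, S. Serfaty, *Vortices in the Magnetic Ginzburg–Landau Model*, Birkhäuser, 2007, Chapter 13.

[T] X. Tolsa, Interactions between quantitative rectifiability, singular integrals, and boundary value problems for harmonic functions, Proc. ICM 2026, arXiv:2607.16457.
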